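# The non-Hermitian threefold way: bulk eigenvalues from hard edge singular values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Non-Hermitian random matrices fall into 38 symmetry classes. Hamazaki, Kawabata, Kura and Ueda conjectured that these produce only three kinds of local bulk eigenvalue statistics, selected by the transposition symmetry alone. We prove this for the balanced Gaussian ensembles of all classes. We also find the joint limit of the eigenvalues near a bulk point $z$ and the smallest singular values of $X-z$. The singular values form a classical hard edge process $S$, and the eigenvalues are the zeros of $\det(1-wS^{-1}\mathcal O)$, where $\mathcal O$ is an independent Gaussian matrix. The proof uses no joint eigenvalue density. It shows that a compression of the resolvent becomes invariant under a large compact group.

## 1 Introduction

### 1.1 State of the art

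For bi-unitarily invariant complex matrices, the singular value law and the eigenvalue law determine each other [1]. Allard and Kieburg [2] used this to correlate one eigenvalue with several singular values, and Allard [3] took the hard edge limit. The applications behind these works include open quantum systems, QCD and topological phases. There the matrices usually carry symmetries that destroy bi-unitary invariance.

These symmetries give 38 classes [4, 5]. Their singular value statistics reduce to Hermitian ensembles [6], but their eigenvalue statistics are much less understood. From numerics and small matrices, Hamazaki, Kawabata, Kura and Ueda [7] predicted a threefold way. Away from the axes and the edge, every class should have the local statistics of complex Ginibre, complex symmetric or complex self-dual matrices.

This is known for the three Ginibre ensembles [8–10] and some other determinantal or Pfaffian models; see [11]. The universality theorems [12, 13] change the entry distribution within a Ginibre class. For classes with a transposition symmetry, analytic work has centred on densities and moments of characteristic polynomials; see [14] and the recent account [15]. We know of no proof of the conjecture across the classes.

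Several ingredients below have predecessors. Cauchy laws for resolvent blocks appear in [16, 17], and zeros of Gaussian matrix pencils in [18]. Our local law follows the pattern of [19, 20], and our overlap bounds are Gaussian counterparts of estimates in [21, 22]. We include their proofs because we need them in every class.

### 1.2 Main results

Let $N=dn$ with $d$ fixed. A *symmetry* is a map
$$\gamma(X)=\varepsilon_\gamma J_\gamma X^\circ J_\gamma^{-1},\qquad \varepsilon_\gamma=\pm1,\quad X^\circ\in\{X,X^*\},$$
where $J_\gamma$ is $u_\gamma\otimes1_n$ with a fixed $u_\gamma\in\mathrm U(d)$, possibly composed with complex conjugation. The three binary choices give eight types.

**Definition 1.1.** A *class* is a group $\Gamma$ of symmetries containing at most one of each type. It is *balanced* if $\operatorname{tr}J_\gamma=0$ for every $\gamma\ne1$ with $J_\gamma$ unitary. Its Gaussian ensemble is
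$$X=|\Gamma|^{-1/2}\sum_{\gamma\in\Gamma}\gamma(Z),$$
where $Z$ has independent centred complex Gaussian entries of variance $1/N$.

Balance means equal sublattices and metrics of split signature. Each of the 38 classes has a balanced realisation: replace $J_\gamma$ by $\bigoplus_\chi\chi(\gamma)J_\gamma$, summed over the characters $\chi$ of $\Gamma$.

Let $\mathsf t$ denote a symmetry $X\mapsto JX^*J^{-1}$ with $J$ antiunitary, that is, a transposition with sign $+$. Put
$$\beta=2\ \text{ if }\Gamma\text{ has no such element},\qquad \beta=1\ \text{ if }J_{\mathsf t}^2=1,\qquad \beta=4\ \text{ if }J_{\mathsf t}^2=-1 .$$
Throughout, $|z|<1$, $z\notin\mathbb R\cup i\mathbb R$ and $\kappa=\sqrt{1-|z|^2}$. With $z_j$ the eigenvalues of $X$, counted with multiplicity, set
$$\Xi_N=\sum_j\delta_{\sqrt N(z_j-z)}.$$

**Theorem 1.2 (Threefold way).** *For every balanced class, $\Xi_N$ converges in law, in the vague topology, to a point process $\Xi_\beta$ that depends only on $\beta$.*

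The limit is built from singular values. Let $m'=m$ for $\beta=1,2$ and $m'=m/2$ for $\beta=4$. Draw $m'$ points from the Jacobi density
$$\text{const}\cdot\prod_{i<j}|x_i-x_j|^\beta\quad\text{on }[0,1]^{m'}.\tag{1.1}$$
List them increasingly as $x_1,\dots,x_m$, each twice if $\beta=4$. As $m\to\infty$, the sequence $(m\sqrt{x_i})_i$ converges in law to the classical hard edge process $s_1\le s_2\le\cdots$ [23]. Write $S=\operatorname{diag}(s_i)$.

Let $Z$ be an infinite matrix of standard complex Gaussians, independent of $S$, and let $\Omega=\bigoplus\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For $\beta=2,1,4$ respectively, set
$$\mathcal O=Z,\qquad \mathcal O=\frac{Z+Z^T}{\sqrt2},\qquad \mathcal O=\frac{Z+\Omega Z^T\Omega^{-1}}{\sqrt2}.$$

**Theorem 1.3 (Eigenvalues and singular values).** *The limit*
$$\mathcal F_\beta(w)=\lim_{k\to\infty}\det\big[\delta_{ij}-w\,s_i^{-1}\mathcal O_{ij}\big]_{i,j=1}^{2k}$$
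*exists locally uniformly, in probability. Let $\Xi_\beta$ be its zero process, and let $\sigma_1\le\sigma_2\le\cdots$ be the singular values of $X-z$. For every balanced class,*
$$\big(\Xi_N,\ (N\kappa\,\sigma_i)_{i\ge1}\big)\longrightarrow\big(\Xi_\beta,\ (s_i)_{i\ge1}\big)\quad\text{in law}.$$

**Corollary 1.4.** *$\Xi_2$ is the infinite Ginibre process, and the laws of $\Xi_1,\Xi_2,\Xi_4$ are pairwise different.*

Theorem 1.3 contains Theorem 1.2. To prove it, we compress the resolvent at $z+w/\sqrt N$ to a small random subspace and regard its graph as a holomorphic curve in $w$. We show that the curve is nearly straight and that its law is nearly invariant under a compact group depending only on $\beta$. These two properties determine the limit.

Section 2 collects the tools. Section 3 treats the singular values and vectors, and Section 4 the compressed resolvent. Section 5 proves the main results. Examples and a discussion follow in Sections 6 and 7.

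## 2 Preliminaries

### 2.1 Notations

We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and $\langle A\rangle=N^{-1}\operatorname{tr}A$. An event holds *w.o.p.* if it fails with probability smaller than every power of $1/N$.

For $\zeta\in\mathbb C$ and $\eta=K/N>0$, put $Y=Y_\zeta=X-\zeta$ and
$$p=\eta^2(Y^*Y+\eta^2)^{-1},\quad q=\eta^2(YY^*+\eta^2)^{-1},\quad T=\eta^{-2}pY^*,\quad\tau=\operatorname{tr}p=\operatorname{tr}q .$$
Then
$$TY=1-p,\qquad YT=1-q,\qquad TT^*\le\eta^{-2}p,\qquad T^*T\le\eta^{-2}q.\tag{2.1}$$
The first variations are
$$\delta p=-T\,\delta X\,p-p\,\delta X^*T^*,\qquad \delta T^*=\eta^{-2}q\,\delta X\,p-T^*\delta X^*T^*.\tag{2.2}$$

We normalise every unitary $J_\gamma$ by $J_\gamma^2=1$. Apart from $1$ there are at most three of them. We write $L$ for the one with $X=-LXL$, and $H$ for those with $X=\pm HX^*H$. The product of two is proportional to the third.

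Define $\gamma\zeta\in\{\pm\zeta,\pm\bar\zeta\}$ by $\gamma(Y_\zeta)=Y_{\gamma\zeta}$. Only $1$ and $\mathsf t$ fix $z$. Conjugation by $J_\gamma$ sends $(p,q,T)_\zeta$ to $(p,q,\pm T)_{\gamma\zeta}$ if $\gamma$ has no adjoint, and to $(q,p,\pm T^*)_{\gamma\zeta}$ otherwise. Note also that $X^*$ has the same law as $X$.

### 2.2 Integration by parts

Define
$$[A,B]_\gamma=\begin{cases}\varepsilon_\gamma\operatorname{tr}(AJ_\gamma)\operatorname{tr}(J_\gamma B),&J_\gamma\text{ unitary},\\ \varepsilon_\gamma J_\gamma^2\operatorname{tr}(J_\gamma A^*J_\gamma^{-1}B),&J_\gamma\text{ antiunitary}.\end{cases}$$

**Lemma 2.1.** *Let $W(X)$ be a matrix function with $\delta W=\sum A\,\delta X\,B+\sum A'\delta X^*B'$, and set*
$$\mathcal S(W)=N\operatorname{tr}(X^*W)-\sum_{\gamma\text{ linear}}\sum[A,B]_\gamma-\sum_{\gamma\text{ antilinear}}\sum[A',B']_\gamma .$$
*If $W$ and the scalar function $F$ are smooth with polynomially bounded derivatives, then*
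$$\mathbb E[\mathcal S(W)F]=\mathbb E[D_WF],\qquad D_WF=\sum_\gamma\partial_tF\big(X+\gamma(tW)\big)\big|_{t=0},$$
*where $\partial_t$ is the Wirtinger derivative.*

*Proof.* As a real Gaussian vector, $X$ has covariance $(2N)^{-1}\sum_\gamma\gamma$. Hence $N\,\mathbb E[\bar X_{ij}F]=\mathbb E[D_{E_{ij}}F]$ for the matrix units $E_{ij}$. Apply this to $W_{ij}F$ and sum over $i,j$. ∎

### 2.3 Holomorphic curves

We identify a subspace with its orthogonal projection $\Pi$ and use the distance $\|\Pi-\Pi'\|_2$. The graph of a matrix $B$ is the range of $\binom1B$. A holomorphic curve of subspaces can be written near $w=0$ as
$$g_0\operatorname{graph}\phi(w),\qquad g_0\text{ unitary},\quad\phi(0)=0 .$$
The singular values of $\phi(w)$ and of $(1-\Pi_w)\Pi_0$ are the tangents and the sines of the same angles. The *energy density* of the curve is
$$\rho(w)=\lim_{w'\to w}\frac{\|(1-\Pi_{w'})\Pi_w\|_2^2}{|w-w'|^2}.$$
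For the graph of $B(w)$ it equals $\|(1+BB^*)^{-1/2}B'(1+B^*B)^{-1/2}\|_2^2$.

Expanding this formula for $B=\phi$ gives $\partial\bar\partial\rho(0)=\|\phi''(0)\|_2^2-2\|\phi'(0)^*\phi'(0)\|_2^2$. So $\Delta\rho\ge-8\rho^2$ everywhere, in every dimension. The mean value inequality [24, Lemma 4.3.2] then states that, for a disc $D(w,\delta)$,
$$\int_{D(w,\delta)}\rho<\frac\pi{64}\quad\Longrightarrow\quad\rho(w)\le\frac8{\pi\delta^2}\int_{D(w,\delta)}\rho .\tag{2.3}$$

We call a sequence of random curves *straight* if $\|\phi'(0)\|_2\le C$ with probability tending to one and, for every fixed $r$,
$$\sup_{|w|\le r}\|\phi(w)-w\phi'(0)\|_2\to0,\qquad\|\phi'(0)\|\to0\qquad\text{in probability}.$$
It suffices that, for every fixed $r$ and with probability tending to one,
$$\sup_{|w|\le r}\|(1-\Pi_w)\Pi_0\|=o(1),\qquad\sup_{|w|\le r}\|(1-\Pi_w)\Pi_0\|_2\le Cr,\tag{2.4}$$
with $C$ independent of $r$. Indeed, Cauchy's estimate then bounds the nonlinear part of $\phi(w)$ by $C|w|^2/r$ for $|w|\le r/2$.

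### 2.4 Probes and compact symmetric spaces

From now on $m$ is a multiple of $d$ of order $N^{1/100000}$. The symmetries act on $\mathbb C^m$ through the same matrices $u_\gamma$.

The *standard probes* are $N\times m$ matrices $P,Q$, independent of $X$. The entries of $Q$ are independent complex Gaussians of variance $1/m$. If $\beta=2$, then $P$ is an independent copy of $Q$. Otherwise $P=J_{\mathsf t}QJ_{\mathsf t}^{-1}$.

We use standard Gaussian bounds [25]. For deterministic $M$, w.o.p.,
$$\|P^*MQ\|_2\le C\|M\|_2,\qquad\|P^*MQ\|\le C\big(\|M\|+m^{-1/2}\|M\|_2\big),\tag{2.5}$$
and the same holds with either probe omitted. For independent probes, apply Chevet's inequality and concentration twice. For dependent probes, decouple first: $\mathbb EP^*MQ=0$, and the difference of two independent copies is a sum of two forms with independent probes. Moreover, on a fixed subspace of dimension at most $k$, where $m^{1/4}\le k\le m/2$, the singular values of $P^*$ and $Q^*$ are w.o.p. at least $c$ and within $C\sqrt{k/m}$ of $1$.

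Let $\mathcal V$ be $\mathbb C^{m\times m}$ if $\beta=2$, and the space of $m\times m$ matrices fixed by $\mathsf t$ otherwise. In a suitable basis $\mathsf t(A)$ is $A^T$ or $\Omega A^T\Omega^{-1}$. A group $\mathcal G_0$ acts irreducibly on $\mathcal V$, by $A\mapsto U_1AU_2$ for $\beta=2$ and by $A\mapsto\mathsf t(U)AU$ otherwise, with unitary $U_1,U_2,U$.

The graphs of elements of $\mathcal V$ are dense in a compact symmetric space $\mathcal G/\mathcal G_0$. Here $\mathcal G\subset\mathrm U(2m)$ is $\mathrm U(2m)$, $\mathrm{USp}(2m)$ or $\mathrm{SO}(2m)$ for $\beta=2,1,4$. It contains $\mathrm{SU}(2)^{m'}$, one factor for each coordinate of $\mathbb C^m$ (each pair of coordinates if $\beta=4$). Every element of $\mathcal G$ has a Cartan decomposition
$$k\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}k',\qquad k,k'\in\mathcal G_0,\quad\theta=\operatorname{diag}(\theta_i).\tag{2.6}$$
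For a Haar element we may take $k'$ Haar and independent of $\theta$, and $x_i=\cos^2\theta_i$ has the law (1.1) [26].

We need two bounds for this law:
$$\mathbb P(x_1\le t)\le Cm^2t,\qquad\mathbb P\big(m\sqrt{x_i}\ge c\,i^{2/3}\text{ for all }i\big)\ge1-Cc .\tag{2.7}$$
The first follows by rescaling (1.1) to $[t,1]$. For the second, integrate (1.1) by parts against the vector field $x(1-x)/(x+t)$. This gives $t\,\mathbb E(\sum_i(x_i+t)^{-1})^2\le Cm^2$. Hence the expected number of $i$ with $m\sqrt{x_i}\le s$ is at most $Cs$. Now apply Markov's inequality on dyadic ranges of $i$.

**Lemma 2.2.** *Let $\phi\in\mathcal V$, and let $\psi$ be its image under a Haar element of $\mathcal G_0$.*

1. *If $|I|=l$, then $\mathbb E\|\psi_{II}\|_2^{2l}\le(Cl\|\phi\|_2/m)^{2l}$ and $\mathbb E|\det\psi_{II}|^2\le(Cl\|\phi\|_2^2/m^2)^l$.*
2. *$\mathbb E|\psi_{ij}|^2=(1+O(1/m))\|\phi\|_2^2/m^2$ for all but at most $2m$ pairs $(i,j)$.*
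3. *If $\|\phi\|_2\to1$ and $\|\phi\|\to0$, then each fixed corner of $m\psi$ converges in law to the same corner of $\mathcal O$.*

*Proof.* (1) Write an $m\times m$ Gaussian matrix of entry variance $1/m$ as $Z=|Z^*|U$. By irreducibility, $\mathbb E[\mathsf t(Z)\phi Z\mid U]=c_m\mathsf t(U)\phi U$, and $c_m$ is bounded below by the quarter circle law. For $\beta=2$ use two independent matrices. By Jensen's inequality and decoupling, we may replace the unitary factors by independent Gaussian ones. Multiplying by $l$ Gaussian columns multiplies the $L^{2l}$ norm of $\|\cdot\|_2$ by at most $C\sqrt{l/m}$. This gives the first bound. The second follows from $|\det\psi_{II}|^2\le(\|\psi_{II}\|_2^2/l)^l$.

(2) This is Schur orthogonality.

(3) We may take $\phi$ diagonal. A fixed number of columns of $\sqrt m\,U$ equals a standard Gaussian matrix times a matrix tending to the identity. Lindeberg's theorem then applies. ∎

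## 3 Singular values and singular vectors

### 3.1 A local law

For unitary $J$, set $a_J=\langle Jp\rangle/\eta$, $\tilde a_J=\langle Jq\rangle/\eta$ and $g_J=\langle JT\rangle$. Write $a=a_1=\tau/K$ and $g=g_1$.

**Proposition 3.1.** *Fix $\epsilon>0$. The following hold w.o.p., uniformly for $\zeta$ near $\Gamma z$. First, $a\le2$ for $K\ge N^\epsilon$. Second, for $N^\epsilon\le K\le N^{1/2}$,*
$$\big|a-\sqrt{1-|\zeta|^2}\big|+|g+\bar\zeta|+\sum_{J\ne1}|g_J|\le K^{-1/2}.$$

*Proof.* We have $LY+YL=-2\zeta L$ and $HY-\varepsilon Y^*H=(\varepsilon\bar\zeta-\zeta)H$. Take the trace of the first against $T$ and of the second against $p$. Since $\operatorname{tr}L=0$,
$$|g_L|\le C\eta a,\qquad|a_H|\le C\eta|g_H|.\tag{3.1}$$

Apply Lemma 2.1 to $W=p/\eta,\ Lp/\eta,\ T^*H,\ T^*$. By (2.1), the antiunitary $J$ contribute $O(a/K)$ to $N^{-2}\mathcal S(W)$. Let $\Theta$ denote the rest of $N^{-2}\mathcal S(W)$, and put $M=1+a+\langle|T|\rangle$. By (2.2) and (3.1), up to errors $O(\eta M^3)$, the four values of $\Theta$ are
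$$(\bar\zeta+g)a,\qquad(\bar\zeta-g)a_L,\qquad(\bar\zeta+\varepsilon\bar g)\bar g_H,\qquad1+\bar\zeta\bar g-a^2+\tilde a_La_L+\sum_H\varepsilon\bar g_H^2.\tag{3.2}$$
Each $\Theta$ is a quadratic polynomial in the $a_J,\tilde a_J,g_J$ and their conjugates. Since $\|W\|_2\le\sqrt\tau/\eta$, applying $N^{-2}D_W$ to any of these gives $O(a/K^2)$. Taking $F=\bar\Theta|\Theta|^{2l-2}$ and using Hölder's inequality, we get
$$\|\Theta\|_{L^{2l}}\le C_l\|M\|_{L^{2l}}/K.\tag{3.3}$$

By Wick's formula, the moments of $X$ converge to those of a circular element. Indeed, crossing pairings and antiunitary $J$ give lower order terms, and an innermost pair with unitary $J\neq1$ gives the factor $\operatorname{tr}J=0$. So for fixed $\eta$, the quantity $a$ concentrates at the positive solution of $a=(a+\eta)/((a+\eta)^2+|\zeta|^2)$. This solution is at most $1$ and tends to $\sqrt{1-|\zeta|^2}$ as $\eta\to0$. Hence, for a small constant $\eta_0$, w.o.p. $a\le2$ for $\eta\ge\eta_0$ and $a\ge\kappa/2$ at $\eta_0$.

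Suppose that $\kappa/2\le a\le2$ holds w.o.p. on $[\eta_1,\eta_0]$. Let $\delta=\epsilon/10$, and consider $\eta\ge\max(\eta_1N^{-\delta},N^{\epsilon-1})$. The function $\eta a$ increases in $\eta$, while $a/\eta$ decreases. Also $\langle|T|\rangle$ is bounded by a constant times $1$ plus the sum of $a$ over the dyadic scales in $[\eta,1]$. So $M\le N^\delta\log^2N$. By (3.3) and a net argument, $|\Theta|\le N^{2\delta}/K$ w.o.p. on this whole range.

On this event, decrease $\eta$ by factors of at most two. At each step, monotonicity gives $\kappa/4\le a\le4$ and $M\le C\log(2/\eta)$. So the four expressions in (3.2) are $O(\eta\log^3(2/\eta)+N^{2\delta}/K)$. The first gives $g\approx-\bar\zeta$. As $\zeta$ is off the axes, the next two give $a_L\approx0$ and $g_H\approx0$. The last gives $a^2\approx1-|\zeta|^2$, which restores $\kappa/2\le a\le2$. Finitely many rounds reach $\eta=N^{\epsilon-1}$. ∎

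Split $G=Y^{-1}=G^<+G^>$ according to whether the singular values of $Y$ are at most $k/N$ or larger. For $k\ge N^\epsilon$, the proposition gives w.o.p.
$$\operatorname{rank}G^<\le4k,\qquad\|G^>\|\le N/k,\qquad\|G^>\|_2^2\le4N^2/k.\tag{3.4}$$

### 3.2 Overlaps

Fix $r$, and let $\mathcal D$ be the union of the discs of radius $r/\sqrt N$ about the points of $\Gamma z$. Subscripts $1,2$ refer to points $\zeta_1,\zeta_2\in\mathcal D$. Define
$$\rho_{12}=\frac{\operatorname{tr}(q_1p_2)}{N\eta^2},\qquad E_\zeta=\sqrt N\,(g+\bar\zeta).$$

**Proposition 3.2.** *For $N^\epsilon\le K\le N^{1/10}$, uniformly on $\mathcal D$:*

1. *$\mathbb E|E_\zeta|^2\le C/K$.*
2. *If $\zeta_1,\zeta_2$ lie in the same disc, then $\mathbb E\rho_{12}=1+O(K^{-1/2})$.*
3. *If they lie in different discs, then $\rho_{12}\le CK/N$ w.o.p., and $\mathbb E\operatorname{tr}(p_1p_2+q_1q_2)\le CK^2N^{-1/2}$.*

*Proof.* All quantities are polynomially bounded, so we may assume the event of Proposition 3.1. By (2.1),
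$$\|T_1p_2^{1/2}\|_2,\ \ \|q_1^{1/2}T_2\|_2\ \le\ \eta^{-1}\|q_1^{1/2}p_2^{1/2}\|_2=\sqrt{N\rho_{12}}.\tag{3.5}$$
Insert $\zeta_2-\zeta_1=Y_1-Y_2$ between $q_1^{1/2}$ and $p_2^{1/2}$, and use $\|q^{1/2}Y\|,\|Yp^{1/2}\|\le\eta$. This shows that (3.5) is $O(\sqrt K)$ for different discs, which is the first claim in (3).

Below we use (3.5), Cauchy–Schwarz, and the bounds
$$\|p^{1/2}\|_2\lesssim\sqrt K,\quad\|T\|_2\lesssim\frac{\sqrt K}\eta,\quad|\operatorname{tr}LT|\lesssim K,\quad|\operatorname{tr}HT|\lesssim\frac N{\sqrt K},\quad|\operatorname{tr}Hp|\lesssim\eta\sqrt K .$$
A prime replaces $\zeta$ by $\gamma\zeta$. For $L$ and for antilinear $\gamma$, this changes the disc. Let $\hat\rho$ be $1$ plus the maximum of $\rho$ over pairs from $\Gamma\zeta_1\cup\Gamma\zeta_2$, and let $\bar\rho=\sup\mathbb E\hat\rho<\infty$.

*The field $W=p$.* The antiunitary terms are $\operatorname{tr}(T'p)$ and $\operatorname{tr}(p'T^*)$, up to sign. Therefore
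$$\mathcal S(p)=\sqrt N\,\tau E+O\big(K^2+\sqrt{NK\hat\rho}\big).$$
Take $F=\bar E$. In $\sqrt N D_p\bar E$, a linear $\gamma$ contributes $\eta^{-2}\operatorname{tr}(q\gamma(p)p)=O(N\hat\rho)$, and an antilinear one contributes $-\operatorname{tr}(T^*\gamma(p)T^*)=O(N)$. Since $\tau\asymp K$, Lemma 2.1 gives
$$K\,\mathbb E|E|^2\le C\bar\rho.\tag{3.6}$$

*The field $W=p_2T_1^*$, with both points in one disc.* By (2.2), $\delta W$ has four terms. The table bounds their contributions from $\gamma\ne1$, up to constants. The first two rows come with $\delta X$ and the last two with $\delta X^*$.

| $(A,B)$ | unitary $J$ | antiunitary $J$ |
|---|---|---|
| $(T_2,\ p_2T_1^*)$ | $K\sqrt{NK\hat\rho}$ | $\lvert\operatorname{tr}T_2'p_2T_1^*\rvert\le N\hat\rho$ |
| $(\eta^{-2}p_2q_1,\ p_1)$ | $\eta^{-2}\lvert\operatorname{tr}p_2q_1L\rvert K\lesssim K\sqrt{NK\hat\rho}$ | $\eta^{-2}\lvert\operatorname{tr}p_1'q_2'p_1\rvert\le N\hat\rho$ |
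| $(p_2,\ T_2^*T_1^*)$ | $\eta\sqrt K\cdot K\eta^{-2}=N\sqrt K$ | $\lvert\operatorname{tr}p_2'T_2^*T_1^*\rvert\lesssim N$ |
| $(p_2T_1^*,\ T_1^*)$ | $\lvert\operatorname{tr}T_1^*q_2'H\rvert NK^{-1/2}\lesssim N\sqrt K$ | $\lvert\operatorname{tr}T_1'p_2'T_1^*\rvert\le N\hat\rho$ |

Adding the terms from $\gamma=1$, we obtain
$$N^{-1}\mathcal S(W)=\tau_2-\rho_{12}\tau_1+\big(\bar\zeta_1+g(\zeta_2)\big)\operatorname{tr}(p_2T_1^*)+O(\sqrt K\hat\rho).$$
The third term is $O((1+|E_{\zeta_2}|)\sqrt{K\hat\rho})$. Take expectations, and use (3.6) and $\tau=K\kappa+O(\sqrt K)$. This gives $\mathbb E\rho_{12}=1+O(K^{-1/2}\bar\rho)$. Hence $\bar\rho\le C$, which proves (1) and (2).

*The field $W=p_1p_2$, with the points in different discs.* Put $b=\sqrt{NK\hat\rho}$. The corresponding table is:

| $(A,B)$ | unitary $J$ | antiunitary $J$ |
|---|---|---|
| $(T_1,\ p_1p_2)$ | $K^2$ | $\lvert\operatorname{tr}T_1'p_1p_2\rvert\lesssim b$ |
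| $(p_1T_2,\ p_2)$ | $\lvert\operatorname{tr}T_2p_1'L\rvert K\lesssim Kb$ | $\lvert\operatorname{tr}T_2'q_1'p_2\rvert\lesssim b$ |
| $(p_1,\ T_1^*p_2)$ | $K^2$ | $\lvert\operatorname{tr}p_1'T_1^*p_2\rvert\lesssim b$ |
| $(p_1p_2,\ T_2^*)$ | $\lvert\operatorname{tr}p_2q_1'H\rvert N\lesssim Kb$ | $\lvert\operatorname{tr}p_2'p_1'T_2^*\rvert\lesssim b$ |

Thus $\mathcal S(W)=N(\bar\zeta_2+g(\zeta_1))\operatorname{tr}(p_1p_2)+O(Kb)$. Here $\operatorname{tr}(p_1p_2)\ge0$, and its coefficient is $N(\bar\zeta_2-\bar\zeta_1+o(1))$. Taking expectations bounds $\mathbb E\operatorname{tr}(p_1p_2)$ as claimed. The bound for $q_1q_2$ follows by passing to $X^*$. ∎

### 3.3 The graph of the resolvent

From now on the subscript $w$ refers to $\zeta=z+w/\sqrt N$. Consider the holomorphic curve
$$\mathcal E_w=\{(x,y):\eta x=Y_wy\},$$
which is the graph of $\eta G_w$ away from the eigenvalues. Let $\Pi_w$ be its projection.

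**Proposition 3.3.** *For $N^\epsilon\le K\le N^{1/10}$, the curve $\mathcal E_w$ is straight, satisfies (2.4), and has $\|\phi'(0)\|_2\to1$ in probability.*

*Proof.* The columns of $\binom{Y/\eta}1p^{1/2}$ and of $\binom1{-Y^*/\eta}q^{1/2}$ are orthonormal bases of $\mathcal E_w$ and its complement. Therefore
$$\tfrac12\|\Pi_{w_1}-\Pi_{w_2}\|_2^2=\|(1-\Pi_{w_1})\Pi_{w_2}\|_2^2=|w_1-w_2|^2\rho_{12}.\tag{3.7}$$
In particular the energy density $\rho(w)$ is $\rho_{12}$ at $w_1=w_2=w$. By (2.2), $\bar\partial_wE=1-\rho$. So Proposition 3.2(1) gives $\int\varphi\,(\rho-1)\to0$ in probability for every test function $\varphi$.

Take $\delta=1/20$. With probability tending to one, all discs $D(w,\delta)$ with $|w|\le r$ have energy at most $5\pi\delta^2$. By (2.3), $\rho\le40$ on $|w|\le r$. So $\Pi_w$ is Lipschitz there, and the second bound in (2.4) holds.

By (3.7), Proposition 3.2(2) and the parallelogram law,
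$$\mathbb E\|\Pi_w+\Pi_{-w}-2\Pi_0\|_2^2\to0 .$$
Compress this matrix by $1-\Pi_0$. The two surviving terms are positive, so each tends to zero. Thus $\|(1-\Pi_0)\Pi_w\|\to0$, uniformly on $|w|\le r$ by the Lipschitz bound. This is the first bound in (2.4).

Finally, straightness gives $\rho(w)=\|\phi'(0)\|_2^2+o(1)$ locally uniformly, and $\rho\to1$ weakly. ∎

## 4 The compressed resolvent

Let $P,Q$ be standard probes, and define
$$\mathcal R_w=\frac m{N\kappa}P^*G_wQ\in\mathcal V,\qquad\mathcal L_w=\operatorname{graph}\mathcal R_w .$$
Multiplying the probes on the right by unitary matrices shows that the law of this curve is exactly $\mathcal G_0$-invariant.

### 4.1 Straightness

**Lemma 4.1.** *Let $m^{1/10}\le K\le m/\kappa$ and $B_w=\eta P^*G_wQ$. W.o.p., the graphs of $B_w$ extend to a holomorphic curve on $|w|\le r$. The points of $\Xi_N$ in this disc are, with multiplicity, the zeros of the determinant of the upper block of a holomorphic basis of the curve. The curve is straight.*

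*Proof.* We claim that w.o.p., for all $|w|\le r$ and with $C$ independent of $r$,
$$\begin{aligned}Y_wy=\eta Q\xi\ &\Longrightarrow\ \|y\|\le C(\|\xi\|+\|P^*y\|),\\ Y_w^*x=\eta P\xi\ &\Longrightarrow\ \|x\|\le C(\|\xi\|+\|Q^*x\|).\end{aligned}\tag{4.1}$$
Use (3.4) with $k=m/8$, and split $y=y^<+y^>$ accordingly. Then $y^>=\eta G^>Q\xi$, so (2.5) gives $\|y^>\|+\|P^*y^>\|\le C\|\xi\|$. The vector $y^<$ lies in a space of dimension at most $m/2$ that is independent of the probes, so $\|y^<\|\le C\|P^*y^<\|$. This proves the first implication on a net of mesh $N^{-10}$. Moving $w$ to the net changes $Y_wy$ by $O(N^{-10})\|y\|$, which can be absorbed. The second implication is symmetric.

By (4.1), the matrix $[-\eta Q,\ Y_w]$ is surjective, and $(\xi,y)\mapsto(\xi,P^*y)$ is injective on its kernel. The image of this kernel is the required holomorphic curve. The maximal minors of a surjective matrix are proportional to the complementary minors of a basis of its kernel. So the determinant of the $\xi$-block is $\det Y_w$ times a nonvanishing holomorphic function.

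Put $M_w=(1-\Pi_w)\Pi_0$. Then
$$B_0-B_w=\big[-\eta P^*G_w,\ 1\big]\begin{pmatrix}1&0\\0&P^*\end{pmatrix}M_w\begin{pmatrix}Q&0\\0&1\end{pmatrix}\binom1{\eta G_0Q}.$$
Multiply on the left by $(1+B_wB_w^*)^{-1/2}$ and on the right by $(1+B_0^*B_0)^{-1/2}$. The singular values of the left side become the sines of the angles between the two graphs. By (4.1), the two outer factors on the right become bounded. Apply (2.5) to the blocks of $M_w$, on a net in $w$. Then (2.4) for $\mathcal E_w$ implies (2.4) for the compressed curve. ∎

### 4.2 Invariance

**Proposition 4.2.** *Let $\mathcal L'$ be a copy of the curve $\mathcal L$, and let $\mathsf g$ be an independent Haar element of $\mathcal G$. For each fixed $r$ there is a coupling in which, with probability tending to one, $\mathcal L_w$ and $\mathsf g\mathcal L'_w$ are within distance $Cm^{-15}$ for all $|w|\le r$.*

Fix $m^{30}$ points $w_j$ forming a $Cm^{-15}$-net of the disc. On tuples of subspaces, use the metric $\min(1,\max_j\|\Pi_j-\Pi_j'\|_2)$. We write $\approx$ when two laws have Wasserstein distance $O(m^{-40})$, and we apply this notation to matrices through their graphs. Fixed Möbius maps preserve $\approx$.

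**Lemma 4.3.** *Let $(\hat P,\hat Q)$ be independent of $X$ and of one of the following two kinds.*

(a) *$\hat P=\hat Q=|\Gamma|^{-1/2}\sum_\gamma J_\gamma ZJ_\gamma^{-1}$, where $Z$ is $N\times m$ Gaussian with entry variance $1/N$.*

(b) *$\hat P^*$ and $\hat Q$ are the off-diagonal blocks of a Gaussian matrix of class $\Gamma$ and size $m+N$, built from entries of variance $1/N$.*

*Then $(\hat P^*G_{w_j}\hat Q)_j\approx(\kappa\mathcal R_{w_j}-c)_j$, where $c=\bar z$ in case (a) and $c=0$ in case (b).*

*Proof.* Split $G$ at $k=m^{300}$, and call a singular vector *low* if it occurs in $G^<$. By Proposition 3.2 and Markov's inequality, the following holds outside an event of probability $N^{-1/20}$. Two low unit vectors, taken at the points $\zeta(w_j)$ or their $\Gamma$-images, have inner product at most $N^{-1/5}$, unless they are on the same side (left or right) and belong to the same disc. We condition on such an $X$ that also satisfies Proposition 3.1.

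*The part $G^>$.* By (3.4), the entries of $\hat P^*G^>\hat Q$ have variance $O(1/k)$. The mean of this matrix is $\sum_{J\text{ unitary}}\langle JG^>\rangle J$ in case (a), and $\sum_H\varepsilon\langle HG^>\rangle H$ in case (b). For standard probes it is zero.

Compare $G^>$ with $T$ at $K=\sqrt k$. In $\langle J(G^>-T)\rangle$, the low singular values contribute $O(kN^{-1/5})$ and the others $O(K^2/k^2)$. By Proposition 3.1, $\langle JG^>\rangle=-\bar z\,1_{J=1}+O(k^{-1/4})$. Hence $\hat P^*G^>\hat Q=-c+O(m^{-70})$ for all $j$, with probability $1-O(m^{-70})$. The same holds with $c=0$ for the standard probes $\sqrt{m/N}(P,Q)$.

*The part $G^<$.* This depends on the probes only through the Gaussian variables $\sqrt N\,\mathbf u^*\hat Q$ and $\sqrt N\,\mathbf v^*\hat P$, where $\mathbf u$ and $\mathbf v$ run over the low left and right vectors. There are at most $m^{400}$ of them.

The covariance or pseudo-covariance of two such variables is a sum over $\gamma$. The term of $\gamma$ is bounded by $|x^*J_\gamma y|$, where $x,y$ are the two singular vectors involved, and $J_\gamma y$ is a low vector at the image point. So each term is $O(N^{-1/5})$, except for equal sides with $\gamma=1$ and opposite sides with $\gamma=\mathsf t$. These remaining terms are exactly the covariances for standard probes.

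The Powers–Størmer inequality [27] states that $\|\Sigma_1^{1/2}-\Sigma_2^{1/2}\|_2^2\le\operatorname{tr}|\Sigma_1-\Sigma_2|$ for positive semidefinite matrices. It therefore couples the two families of variables to within $N^{-1/20}$, outside an event of probability $N^{-1/30}$.

The singular values of $Y$ above $m/(8N)$ then produce an additive error $m^{O(1)}N^{-1/20}$. Those below span spaces of dimension at most $m/2$, on which $P^*$ and $Q^*$ have bounded left inverses. There we can write the change of probes as multiplication by a matrix close to $1$. Altogether, for each $j$,
$$\hat P^*G\hat Q+c=(1+\Delta_1)\,\kappa\mathcal R\,(1+\Delta_2)+\Delta_3,\qquad\|\Delta_i\|_2=O(m^{-60}).$$
Such a change moves the graph by $O(m^{-60})$, however large $\mathcal R$ is. ∎

*Proof of Proposition 4.2.* Let $\mathcal B_w$ be the $m\times m$ corner of $G_w$ on $\mathbb C^d\otimes\mathbb C^{m/d}$. We compute its law in two ways.

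First, take $\hat Q$ as in case (a). Balance gives $\mathbb E\hat Q^*\hat Q=1$, so $\|\hat Q^*\hat Q-1\|_2\le N^{-1/3}$ w.o.p. The isometry $\hat Q(\hat Q^*\hat Q)^{-1/2}$ intertwines all the $J_\gamma$, and so does the coordinate embedding of $\mathbb C^m$. Their orthogonal complements are isomorphic modules over the semisimple real algebra generated by $i$ and the $J_\gamma$. Hence a unitary matrix commuting with all $J_\gamma$ carries one embedding to the other. Conjugation by this matrix preserves the law of $X$. Lemma 4.3(a) thus gives
$$\mathcal B+\bar z\approx\kappa\mathcal R .$$

Second, let $X_{22}$ be the complementary minor. The Schur complement formula reads
$$\mathcal B_w^{-1}=X_{11}-\zeta-X_{12}(X_{22}-\zeta)^{-1}X_{21}.$$
The matrix $X_{22}$ is $\sqrt{1-m/N}$ times an ensemble of the same class, and $\|X_{11}-\zeta+z\|_2\le N^{-1/3}$ w.o.p. Lemma 4.3(b), applied to this minor, gives
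$$-\mathcal B^{-1}-z\approx\kappa\mathcal R^\circ,$$
where $\mathcal R^\circ$ is the standard compression for the minor. The rescaling moves the points $\zeta$ by only $O(m/N)$.

Eliminating $\mathcal B$, we find $\mathcal R\approx(\bar z\mathcal R^\circ-\kappa)(z+\kappa\mathcal R^\circ)^{-1}$. In terms of graphs,
$$\mathcal L\approx h\mathcal L^\circ,\qquad h=\begin{pmatrix}z&\kappa\\-\kappa&\bar z\end{pmatrix}\in\mathrm{SU}(2).$$
Both $\mathcal L$ and $\mathcal L^\circ$ are $\mathcal G_0$-invariant. So $k\mathcal L\approx\mathcal L$, uniformly for $k\in\mathcal G_0\cup h\mathcal G_0h^{-1}$.

Since $z\ne0$ and $\kappa\ne0$, the diagonal circle in $\mathrm{SU}(2)$ and its conjugate by $h$ are distinct. Every element of $\mathrm{SU}(2)$ is therefore a product of a bounded number of elements of these two circles. Apply this in all factors of $\mathrm{SU}(2)^{m'}$ at once, and use (2.6). Every element of $\mathcal G$ is then a product of at most $C(z)$ elements of $\mathcal G_0\cup h\mathcal G_0h^{-1}$.

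As $\mathcal G$ acts isometrically, $k\mathcal L\approx\mathcal L$ uniformly for $k\in\mathcal G$. Averaging over $k$ gives the coupling at the points $w_j$. Both curves are Lipschitz by Lemma 4.1, so the bound extends to the disc. ∎

## 5 Proofs of the main results

Fix $r\ge2$ and use the coupling of Proposition 4.2. Write $\mathcal L'_w=g_0\operatorname{graph}\phi(w)$ with $g_0\in\mathcal G$ and $\phi(w)\in\mathcal V$. The element $\mathsf gg_0$ is Haar and independent of $\phi$. By (2.6), $\mathsf g\mathcal L'_w$ has the basis
$$k\binom{\cos\theta-\sin\theta\,\psi(w)}{\sin\theta+\cos\theta\,\psi(w)},\qquad\psi=k'\cdot\phi,\tag{5.1}$$
where $\theta$, $k'$ and $\phi$ are independent.

Put $D=\operatorname{diag}(D_i)=\tan\theta$, in decreasing order, and $\hat s_i=m/D_i$. Then $(\hat s_i)$ converges in law to $(s_i)$, and $\hat s_i\ge m\sqrt{x_i}$. Let $\Lambda=\|\phi'(0)\|_2^2$.

### 5.1 The two scales

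**Lemma 5.1.** *In probability, $\Lambda\to1$, and $N\kappa\sigma_i/\hat s_i\to1$ for each fixed $i$.*

*Proof.* Take $K=m^{1/10}$. Then $B_w=\eta P^*G_wQ=\lambda\mathcal R_w$ with $\lambda=K\kappa/m$. Split $G_0$ and $G_1$ at $k=m^{1/3}$. By (3.4), $\|\eta G^>\|_2\to0$.

The low vectors at these two points span spaces of dimension at most $8k$ on each side. There the probes are isometries, up to factors $1+\Delta$ with $\|\Delta\|_2\le Ck/\sqrt m\to0$. Hence, for fixed isometries $\iota_1,\iota_2$ on these spaces,
$$B_w=(1+\Delta_1)\,\iota_1\,\eta G_w^<\,\iota_2^*\,(1+\Delta_2)+\Delta_3,\qquad w=0,1,\tag{5.2}$$
with all $\|\Delta_i\|_2\to0$.

Comparing the singular values in (5.2) at $w=0$ gives the second claim, because $\lambda D_i\to\infty$. With Proposition 3.1 it also gives
$$\sum_i\frac{\lambda^2D_i^2}{1+\lambda^2D_i^2}=K\kappa\,(1+o(1)).\tag{5.3}$$
Here the coupling error $m^{-15}$ is harmless, since multiplication by $\lambda$ distorts distances by at most a factor $Cm$.

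By (5.2), the graphs of $B_0$ and $B_1$ have the same distance as $\mathcal E_0$ and $\mathcal E_1$, up to $o(1)$. Both curves are straight. So by Proposition 3.3, the energy density of $\operatorname{graph}B_w$ at $0$ tends to $1$. Cauchy's estimate transfers this to the curve (5.1), with its lower block multiplied by $\lambda$. There the energy density is
$$e=\sum_{i,j}b_ib_j|\psi'(0)_{ij}|^2,\qquad b_i=\frac{\lambda(1+D_i^2)}{1+\lambda^2D_i^2}=\lambda+\frac{1-\lambda^2}\lambda\cdot\frac{\lambda^2D_i^2}{1+\lambda^2D_i^2}.$$
By (5.3), $\sum b_i=m(1+o(1))$, and $\max b_i\le1/\lambda=o(m)$. Condition on $\theta$ and $\phi$. By Lemma 2.2, $e$ has conditional mean $\Lambda+o(1)$ and bounded conditional second moment, with probability tending to one. Since $e\to1$ in probability, $\Lambda\to1$. ∎

### 5.2 Proof of Theorem 1.3

Let $A(w)$ be the upper block of the basis $g_0\binom1{\phi(w)}$ of a curve. The function $\det A(w)/\det A(0)$ does not depend on the choice of the unitary $g_0$. Call it $f$ for $\mathcal L$ and $\tilde f$ for $\mathsf g\mathcal L'$. By Lemma 4.1, the zeros of $f$ are the points of $\Xi_N$. By (5.1),
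$$\tilde f(w)=\det(1-D\psi(w))=\sum_I(-1)^{|I|}\det\big(m\psi(w)_{II}\big)\prod_{i\in I}\hat s_i^{-1}.\tag{5.4}$$

*Truncation.* Condition on $\theta$ and $\phi$, with $\sup_{|w|\le2r}\|\phi(w)\|_2\le C$. The diagonal phases in $\mathcal G_0$ show that the terms of (5.4) are orthogonal for $\beta=1,2$. For $\beta=4$, the term of $I$ is orthogonal to all but at most $2^{|I|}$ terms, all of the same size. By Lemma 2.2, the terms with $I\not\subset\{1,\dots,2k\}$ sum to a function whose conditional second moment is at most
$$\sum_{I\not\subset\{1,\dots,2k\}}(C|I|)^{|I|}\prod_{i\in I}\hat s_i^{-2}.\tag{5.5}$$
By (2.7), $\hat s_i\ge c\,i^{2/3}$ for all $i$, except with probability $Cc$. Moreover,
$$\sum_{|I|=l}\prod_{i\in I}i^{-4/3}\le x^{-l}\prod_i(1+xi^{-4/3})\le x^{-l}e^{Cx^{3/4}},$$
which is at most $(Cl^{-4/3})^l$ for $x=l^{4/3}$. So (5.5) tends to zero as $k\to\infty$, uniformly in $N$. By Cauchy's formula the truncation error is small uniformly on $|w|\le r$.

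The same estimate applies with $(\hat s,m\psi(w))$ replaced by $(s,w\mathcal O)$. This proves that $\mathcal F_\beta$ exists.

*The finite corner.* Straightness, Lemma 5.1 and Lemma 2.2 show that each fixed corner of $m\psi(w)$ converges in law to that of $w\mathcal O$. This holds conditionally on $\theta$, and uniformly on $|w|\le r$. Together with the truncation, we get
$$(\tilde f,\hat s)\to(\mathcal F_\beta,s)\quad\text{in law}.$$

*Removing the coupling error.* Choose the charts of the two curves within $Cm^{-15}$ of each other. Their upper blocks $A,\tilde A$ then differ by $O(m^{-14})$ in trace norm. For each $w$ the subspace $\mathsf g\mathcal L'_w$ has the invariant law, so (2.7) gives $\mathbb P(\|\tilde A(w)^{-1}\|>t)\le Cm^2/t^2$.

The function $\tilde A$ is Lipschitz. A union bound over $Cm^4$ points therefore gives $\|\tilde A(w)^{-1}\|\le m^4$ at $w=0$ and on the circle $|w|=r$, with probability tending to one. So $f/\tilde f\to1$ uniformly on that circle. By tightness of $\tilde f$ and the maximum principle, $f-\tilde f\to0$ uniformly on the disc.

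Since $\mathcal F_\beta(0)=1$ and $r$ is arbitrary, Hurwitz's theorem gives convergence of the zero processes. Lemma 5.1 gives the joint convergence with the singular values. ∎

### 5.3 Proof of Corollary 1.4

For $\Gamma=\{1\}$, Ginibre's bulk limit [8] identifies $\Xi_2$. In particular $\mathbb P(\Xi_2(D(0,t))\ge2)=O(t^6)$. All points of $\Xi_4$ have even multiplicity, because self-dual matrices have doubled eigenvalues. The process $\Xi_1$ has a simple point with positive probability, by Rouché's theorem on the event that $s_1$ is very small. It remains to separate $\Xi_1$ from $\Xi_2$.

Let $\beta=1$. Condition on $s_3,s_4,\dots$ and on the entries of $\mathcal O$ outside the first $2\times2$ corner. By (1.1) and (2.7), the conditional density of $(s_1,s_2)$ near the origin is at least $c\,s_1s_2(s_2^2-s_1^2)$. If the corner is bounded, then for small $w$,
$$\begin{aligned}s_1s_2\mathcal F_1(w)={}&w^2(\mathcal O_{11}\mathcal O_{22}-\mathcal O_{12}^2)-ws_2\mathcal O_{11}\\&+O\big(s_1s_2+|w|s_1+|w|^2s_2+|w|^3\big).\end{aligned}$$
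Take $\epsilon$ small, and consider the event
$$\sqrt t\le s_2\le\epsilon,\quad s_1\le\frac{\epsilon t^2}{s_2},\quad|\mathcal O_{11}|\le\frac{\epsilon t}{s_2},\quad1\le|\mathcal O_{12}|\le2,\quad|\mathcal O_{22}|\le1 .$$
On it, the term $-w^2\mathcal O_{12}^2$ dominates on $|w|=t$, so there are two zeros in $D(0,t)$. The event has conditional probability at least $c\,t^6\int_{\sqrt t}^\epsilon ds/s$. By Fatou's lemma, $t^{-6}\,\mathbb P(\Xi_1(D(0,t))\ge2)\to\infty$ as $t\to0$. ∎

This logarithm agrees with the small-matrix prediction in [7].

## 6 Examples

Let $H=\operatorname{diag}(1_{N/2},-1_{N/2})$. Theorem 1.2 gives the following bulk limits for Gaussian matrices.

| Constraint on $X$ | Limit |
|---|---|
| none, real, or quaternionic | $\Xi_2$ |
| complex antisymmetric, $X=-X^T$ | $\Xi_2$ |
| pseudo-Hermitian, $X=HX^*H$ | $\Xi_2$ |
| real Hamiltonian, $X=\bar X=-\Omega X^T\Omega^{-1}$ | $\Xi_2$ |
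| complex symmetric, with or without $X=-HXH$ | $\Xi_1$ |
| real pseudo-symmetric, $X=\bar X=HX^TH$ | $\Xi_1$ |
| self-dual, $X=\Omega X^T\Omega^{-1}$, complex or real | $\Xi_4$ |

Only the first row is accessible through the Ginibre densities.

## 7 Discussion

Theorem 1.3 explains why there are three limits. Every symmetry other than $\mathsf t$ sends the low singular vectors at $z$ to low vectors at a distant point, and the two families are asymptotically orthogonal. What remains near $z$ is a hard edge process of singular values and a Gaussian matrix of overlaps. The eigenvalues are a function of these two objects, so their correlation with the small singular values of $X-z$ survives the limit. At the origin of a bi-unitarily invariant ensemble, this is the kind of correlation studied in [2, 3].

The theorem concerns Gaussian entries, balanced realisations and bulk points off the axes. The edge, the axes, unbalanced signatures and other entry distributions are not treated. We have not found closed formulas for the correlation functions of $\Xi_1$ and $\Xi_4$. We distinguished $\Xi_4$ by its multiplicities; that it still differs from the Ginibre process after the doubling is removed, as the numerics of [7] indicate, is not proved here.

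## References

1. M. Kieburg, H. Kösters, Exact relation between singular value and eigenvalue statistics, arXiv:1601.02586.
2. M. Allard, M. Kieburg, Correlation functions between singular values and eigenvalues, arXiv:2403.19157.
3. M. Allard, Hard edge asymptotics of correlation functions between singular values and eigenvalues, arXiv:2501.15765.
4. D. Bernard, A. LeClair, A classification of non-Hermitian random matrices, arXiv:cond-mat/0110649.
5. K. Kawabata, K. Shiozaki, M. Ueda, M. Sato, Symmetry and topology in non-Hermitian physics, Phys. Rev. X 9 (2019).
6. K. Kawabata, Z. Xiao, T. Ohtsuki, R. Shindou, Singular-value statistics of non-Hermitian random matrices and open quantum systems, PRX Quantum 4 (2023).
7. R. Hamazaki, K. Kawabata, N. Kura, M. Ueda, Universality classes of non-Hermitian random matrices, Phys. Rev. Research 2 (2020).
8. J. Ginibre, Statistical ensembles of complex, quaternion, and real matrices, J. Math. Phys. 6 (1965).
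9. A. Borodin, C. D. Sinclair, The Ginibre ensemble of real random matrices and its scaling limits, Comm. Math. Phys. 291 (2009).
10. G. Akemann, M. Kieburg, A. Mielke, T. Prosen, Universal signature from integrability to chaos in dissipative open quantum systems, Phys. Rev. Lett. 123 (2019).
11. S.-S. Byun, P. J. Forrester, Progress on the study of the Ginibre ensembles I: GinUE, arXiv:2211.16223.
12. A. Maltsev, M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries, arXiv:2310.11429.
13. S. Dubova, K. Yang, Bulk universality for complex eigenvalues of real non-symmetric random matrices with iid entries, arXiv:2402.10197.
14. G. Akemann, N. Aygün, M. Kieburg, P. Päßler, Complex symmetric, self-dual, and Ginibre random matrices: analytical results for three classes of bulk and edge statistics, J. Phys. A 58 (2025).
15. P. Päßler, Non-Hermitian random matrices: study of beta-ensembles and symmetry classes, arXiv:2611.40872.
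16. P. W. Brouwer, Generalized circular ensemble of scattering matrices for a chaotic cavity with nonideal leads, Phys. Rev. B 51 (1995).
17. M. Aizenman, S. Warzel, On the ubiquity of the Cauchy distribution in spectral problems, Probab. Theory Related Fields 163 (2015).
18. M. Krishnapur, From random matrices to random analytic functions, Ann. Probab. 37 (2009).
19. P. Bourgade, H.-T. Yau, J. Yin, Local circular law for random matrices, Probab. Theory Related Fields 159 (2014).
20. Y. He, A. Knowles, R. Rosenthal, Isotropic self-consistent equations for mean-field random matrices, Probab. Theory Related Fields 171 (2018).
21. G. Cipolloni, L. Erdős, D. Schröder, Central limit theorem for linear eigenvalue statistics of non-Hermitian random matrices, arXiv:1912.04100.
22. G. Cipolloni, L. Erdős, J. Henheik, D. Schröder, Optimal lower bound on eigenvector overlaps for non-Hermitian ensembles, J. Funct. Anal. 287 (2024).
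23. T. Nagao, P. J. Forrester, Asymptotic correlations at the spectrum edge of random matrices, Nucl. Phys. B 435 (1995).
24. D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, AMS, 2004.
25. R. Vershynin, *High-Dimensional Probability*, Cambridge University Press, 2018.
26. E. Dueñez, Random matrix ensembles associated to compact symmetric spaces, Comm. Math. Phys. 244 (2004).
27. R. T. Powers, E. Størmer, Free states of the canonical anticommutation relations, Comm. Math. Phys. 16 (1970).
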